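# The classification of free boundary and capillary minimal annuli in the ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the immersed minimal annuli that meet the unit sphere at a constant angle. Each has a reflection symmetry exchanging its boundary curves, and the Schwarzian of its Gauss map gives a Hill potential with at most two gaps. We determine exactly which potentials occur and which annuli are embedded. A free boundary annulus with one embedded boundary curve is the critical catenoid. On the other hand, there are continuous families of non-congruent immersed free boundary annuli.

## 1. Introduction

A *capillary annulus* is a minimal immersion $X$ of a compact annulus into $\mathbb R^3$, smooth up to the boundary, such that $|X|=1$ and $\langle X,N\rangle=\cos\theta$ on both boundary curves. Here $N$ is a unit normal and $\theta$ is a constant. The free boundary case is $\theta=\pi/2$.

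### Previous results

Lee and Yeon [LY] proved that a free boundary annulus with both boundary curves embedded has injective Gauss map. They also related immersed annuli to a boundary value problem for the Liouville equation.

Parise and Zhu [PZ] proved the Fraser–Li conjecture: an embedded free boundary annulus is the critical catenoid. They use the spectral characterization of Fraser and Schoen [FS], and report independent work of Chodosh and Gianocca. Souam [So] showed that it suffices for both boundary curves to be embedded, or for the Gauss map to be injective.

Non-rotational immersed free boundary annuli were constructed by Fernández, Hauswirth and Mira [FHM] and by Kapouleas and McGrath [KM]. The paper [FHM] poses the problem of classifying all immersed ones. It also constructs families of capillary annuli deforming catenoids, proves that some non-rotational members are embedded, and conjectures that all are. For nonzero constant mean curvature, Kilian and Smith [KS] proved that free boundary annuli are of finite type.

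### Normalization

The Hopf lemma for $|X|^2$ gives $0<\theta<\pi$. The boundary curves are curvature lines, so the Hopf differential is a real constant in a flat cylinder coordinate [Ni, LY]. This constant is nonzero, because a flat capillary surface is a disc. We can therefore choose $N$ and a coordinate $z=x+iy$, with $x\in\mathbb R/L\mathbb Z$ and $|y|\le t$, such that
$$ds^2=\rho^2|dz|^2,\qquad N_x=2\rho^{-2}X_x,\qquad N_y=-2\rho^{-2}X_y. \tag{1}$$
This fixes $\theta$. On a catenoid, $N$ points away from the axis. Put
$$\delta=\cos\theta,\quad s=\sin\theta,\quad E_-=\frac{-1}{1+\delta},\quad E_+=\frac1{1-\delta},\quad q=\frac{\rho_{zz}}{\rho}.$$
The *potential* $q$ is $-\frac12$ times the Schwarzian of the Gauss map.

### New results

**Theorem A.** *For every capillary annulus, $X(\bar z)$ is the mirror image of $X(z)$ in a fixed plane through the origin. The potential is real on $y=0$, and the spectrum of $-\partial_x^2+q$ on $L^2(\mathbb R)$ is*
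$$\mathcal E=[e_0,e_1]\cup\dots\cup[e_{2g},\infty)\qquad\text{with } g\le2 .$$
*The interval $[E_-,E_+]$ is interior to $\mathcal E$, and there is at most one bounded gap on each side of it. If $g=0$, then $X$ covers a piece of a catenoid.*

For such a set $\mathcal E$, let $R(E)=\prod(E-e_i)$. Take the branch of $\sqrt R$ on the closed upper half-plane that is positive on $(e_{2g},\infty)$. The quasi-momentum is
$$p(E)=\int_{e_0}^E\frac{\prod_{j=1}^g(u-\zeta_j)}{2\sqrt{R(u)}}\,du,$$
where $\zeta_j$ lies in the $j$-th bounded gap and the integral over each bounded gap vanishes. Put $p_j=p(e_{2j})$. Let $\varsigma$ equal $-1,0,1$ on $(-\infty,E_-)$, $[E_-,E_+]$, $(E_+,\infty)$ respectively, and set
$$m_i=\int_{\mathcal E}\frac{\varsigma(u)\,u^i}{\sqrt{R(u)}}\,du\qquad(i\le g-1).$$

**Theorem B (classification).** *Let $\theta\in(0,\pi)$ and $g\in\{1,2\}$. Let $q$ be a real finite-gap potential whose spectrum has $g$ bounded gaps and contains $[E_-,E_+]$ in its interior. A capillary annulus with data $(\theta,q,L,t)$ exists if and only if*
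$$m_{-2}=\dots=m_{g-2}=0, \tag{2}$$
$$4t=m_{g-1},\qquad Lp(0),\,Lp_1,\dots,Lp_g\in\pi\mathbb Z .$$
*It is unique up to $O(3)$.*

By Theorem A, the *core* $y=0$ is a locally convex plane curve. Let $n\ge1$ be its turning number.

**Theorem C.**

1. *A capillary annulus is embedded if and only if $n=1$.*
2. *Up to congruence, the embedded ones other than catenoids form one open arc for each integer $r\ge2$. On the $r$-th arc the annuli have $g=1$, $r$-fold dihedral symmetry and $\theta<\pi/r$. At one end of the arc, $\theta\to\pi/r$.*
3. *Every embedded capillary annulus with $\theta\ge\pi/2$ is a piece of a catenoid. This fails for all $\theta<\pi/2$ sufficiently close to $\pi/2$.*
4. *A free boundary annulus with at least one embedded boundary curve is the critical catenoid.*

Part 1 proves the embeddedness conjecture of [FHM, §8], since $n$ is constant under deformation. Parts 3 and 4 each contain the Fraser–Li conjecture. Our proof does not use [FS], [PZ] or [So].

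**Theorem D.** *There are free boundary annuli with $g=2$. Each belongs to a continuous one-parameter family of pairwise non-congruent free boundary immersions.*

The boundary forms used below are a version of Sklyanin's $K$-matrices [Sk], which were applied to CMC annuli in [KS]. The zero count follows the counting lemma of Sturm–Liouville theory [PT]. The key new step is Lemma 2, which locates all the zeros that this count allows.

## 2. Two Hermitian forms

In this section $X$ is any minimal immersion of the strip $|y|\le t$ satisfying (1). The Gauss equation is
$$\rho\rho_{z\bar z}-|\rho_z|^2=1. \tag{3}$$
By Bonnet's theorem, every positive solution of (3) gives such an immersion. Differentiating (3) in $z$ shows that $q$ is holomorphic.

Let $T_1=X_x/\rho$ and $T_2=X_y/\rho$. Then $\partial_xT_2=(\rho_y/\rho)T_1$ and $\partial_yT_1=(\rho_x/\rho)T_2$. Hence $O_\pm=X-\delta N\mp sT_2$ is constant along $y=\pm t$ if and only if
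$$\pm s\rho_y=\rho^2-2\delta\quad\text{on } y=\pm t. \tag{4}$$
The capillary condition is $O_+=O_-=0$. For $\delta=0$, equations (3) and (4) are the Liouville problem of [LY].

For a solution of $\psi''=(q-E)\psi$ on the strip, put
$$a=\rho^{-1/2}\psi,\qquad b=\rho^{-1/2}(\rho\psi'-\rho_z\psi).$$
The map $(\psi,\psi')\mapsto(a,b)$ has determinant one. By (3),
$$\partial_x\binom ab=\begin{pmatrix}-\frac{i\rho_y}{2\rho}&\frac1\rho\\ -\frac1\rho-E\rho&\frac{i\rho_y}{2\rho}\end{pmatrix}\binom ab,\qquad
\partial_y\binom ab=i\begin{pmatrix}\frac{\rho_x}{2\rho}&\frac1\rho\\ \frac1\rho-E\rho&-\frac{\rho_x}{2\rho}\end{pmatrix}\binom ab .$$
For real $E$, define
$$S_0=|a|^2+|b|^2,\quad S_1+iS_2=2\bar ab,\quad S_3=|a|^2-|b|^2,\quad S=S_1T_1+S_2T_2+S_3N.$$
The system and the frame equations give
$$dS_0=-E\langle S,dX\rangle,\quad \partial_x|a|^2=\frac{S_1}\rho,\quad \partial_xS_2=\frac{\rho_y}\rho S_1,\quad dS=0\ \text{ if }E=0. \tag{5}$$

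On $y=\pm t$, consider the Hermitian form
$$h_\pm=S_0+E\,(2\delta|a|^2\pm sS_2).$$
In the variables $(a,b)$ its matrix is $\begin{pmatrix}1+2\delta E&\mp isE\\ \pm isE&1\end{pmatrix}$, with determinant
$$D(E)=1+2\delta E-s^2E^2=-s^2(E-E_-)(E-E_+).$$
By (5),
$$\partial_xh_\pm=E\rho^{-1}S_1\,(2\delta\pm s\rho_y-\rho^2). \tag{6}$$
Thus (4) holds exactly when $h_\pm$ is constant along $y=\pm t$ for all solutions and all real $E$.

Assume (4). Then $h_\pm$ is a form on the space of solutions. Let $H_\pm(E)$ be its matrix in terms of the Cauchy data $(\psi,\psi')$ at a real base point $x_0$. If $Y_\pm$ is the transfer matrix from $x_0$ to $x_0\pm it$, and $h_\pm$ is written in the variables $(\psi,\psi')$, then
$$H_\pm(E)=Y_\pm(\bar E)^*\,h_\pm\,Y_\pm(E).$$
This formula extends $H_\pm$ to an entire function, with $\det H_\pm=D$. Put $B=\frac12(H_+-H_-)$.

**Lemma 1.** *$B=O(E^2)$ at $E=0$ if and only if $O_+=O_-$.*

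*Proof.* Fix the Cauchy data at $x_0$, and let $u=S_0+E(\delta S_0+\langle X,S\rangle)$. By (5), $du=O(E^2)$. On $y=\pm t$ we have $u=h_\pm+E\langle O_\pm,S\rangle$. At $E=0$ the vector $S$ is constant, and it takes every value as the Cauchy data vary. ∎

For $E=k^2$ and a matrix $H$, write
$$\widehat H=\begin{pmatrix}H_{11}/k&H_{12}\\H_{21}&kH_{22}\end{pmatrix},\qquad J=\begin{pmatrix}0&-i\\ i&0\end{pmatrix}.$$
In the variables $(\psi,\psi')$ we have $\widehat h_\pm=\pm sE(J+O(1/k))$. In the variables $(\psi,\psi'/k)$, the standard Volterra estimate gives $Y_\pm=e^{\mp tkJ}+O(|k|^{-1}e^{t|\operatorname{Re}k|})$. Therefore, as $|k|\to\infty$,
$$\widehat B=sE\Big(\cosh(2tk)\,J+O\big(|k|^{-1}e^{2t|\operatorname{Re}k|}\big)\Big). \tag{7}$$

## 3. The reflection symmetry

Now let $X$ be a capillary annulus. The monodromy $M:\psi\mapsto\psi(\cdot+L)$ has determinant one and, for real $E$, preserves $H_\pm$. So its trace $\Delta(E)$ is real for real $E$. On $(E_-,E_+)$ the forms are definite, so $|\Delta|\le2$ there.

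As $E\to-\infty$, we have $\Delta=e^{L\sqrt{-E}}(1+o(1))$. Hence there is $e_0\le E_-$ with $\Delta(e_0)=2$ and $\Delta>2$ on $(-\infty,e_0)$. On that interval write $\Delta=2\cosh L\kappa$ with $\kappa>0$. Then $\kappa\to0$ at $e_0$, and $\kappa=\sqrt{-E}+o(1)$ at $-\infty$.

**Lemma 2.** *There is a continuous real function $\alpha$ on $(-\infty,e_0)$ such that $|\alpha-4t\kappa|<\pi$, and $B(E)=0$ whenever $\alpha(E)\in2\pi\mathbb Z$.*

*Proof.* Take solutions $\psi,\tilde\psi$ with multipliers $e^{L\kappa},e^{-L\kappa}$ and Wronskian $W(\psi,\tilde\psi)=1$. By invariance, both are null for $H_\pm$. So $H_\pm$ is determined by $c_\pm=H_\pm(\psi,\tilde\psi)$, and $|c_\pm|^2=-D>0$. The unit complex number $c_-/c_+$ does not depend on the normalization of $\psi$, and it is continuous in $E$.

The linear functional $H_\pm(\psi,\cdot)$ equals $c_\pm W(\psi,\cdot)$. Comparing second components in the variables $(a,b)$ on $y=\pm t$ gives
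$$\bar b\mp isE\bar a=c_\pm a .$$
Multiply by $\rho a$, take real parts, and use (5):
$$\partial_xS_0=2|E|\operatorname{Re}(c_\pm\psi^2)\qquad\text{on }y=\pm t .$$
Now multiply by $e^{-2\kappa x}$ and integrate over a period. Since $e^{-2\kappa x}S_0$ is periodic, the left side gives $2\kappa\int e^{-2\kappa x}S_0\,dx>0$. The function $e^{-2\kappa z}\psi^2$ is holomorphic and periodic, so its integral $Z$ over a horizontal period does not depend on $y$. Hence
$$\operatorname{Re}\big(c_+e^{2i\kappa t}Z\big)>0,\qquad \operatorname{Re}\big(c_-e^{-2i\kappa t}Z\big)>0 .$$
It follows that $e^{-4i\kappa t}c_-/c_+\neq-1$. Define $\alpha$ to be $4t\kappa$ plus the principal argument of this number. Then $c_-/c_+=e^{i\alpha}$, which proves the lemma. ∎

**Proposition 3.** *The potential is real on $y=0$, and $B=fJ$, where*
$$f(E)=CE^2\prod_{i\ge1}(1-E/\lambda_i),\qquad C>0,\qquad e_0>\lambda_1>\lambda_2>\cdots. \tag{8}$$

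*Proof.* On the circles $|k|=\pi j/(2t)$, $j\in\mathbb N$, the function $|\cosh 2tk|$ is bounded below by a fixed positive multiple of $e^{2t|\operatorname{Re}k|}$. By (7) and Rouché's theorem, for large $j$ the function $\det B$ has as many zeros in $|E|<(\pi j/2t)^2$ as $E^2\cosh^2(2t\sqrt E)$. That number is $2j+2$.

At $E=-(\pi j/2t)^2$ we have $\alpha>2\pi j-\pi-o(1)$, while $\alpha<2\pi$ near $e_0$. So $\alpha$ takes the values $2\pi,\dots,2\pi(j-1)$ in between. This gives $j-1$ distinct zeros of $B$, each at least a double zero of $\det B$. By Lemma 1, $\det B$ vanishes to order at least four at $0$. Since $2(j-1)+4=2j+2$, these orders are exact and there are no other zeros.

Call the negative zeros $\lambda_i$, and put $f_0=E^2\prod(1-E/\lambda_i)$. The function $\det B$ has order at most $\frac12$, so by Hadamard's theorem it is a nonzero constant times $f_0^2$. The matrix $K=B/f_0$ is entire. On the circles above, (7) shows that $\widehat K$ is a bounded scalar times $J+O(1/k)$. Thus $K$ is bounded there, $K_{22}\to0$, and $K_{12}+K_{21}\to0$. By the maximum principle and Liouville's theorem,
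$$K=CJ+\operatorname{diag}(\beta(x_0),0),$$
with $C$ and $\beta$ real and independent of $E$. The number $C^2=-\det K\ne0$ is independent of $x_0$, and $C>0$ by (7).

As a form on solutions, $B$ does not depend on the base point. So for real $E$, the quantity $2C\operatorname{Im}(\bar\psi\psi')+\beta|\psi|^2$ is constant along the real axis. Differentiating gives
$$(2C\operatorname{Im}q+\beta')|\psi|^2+2\beta\operatorname{Re}(\bar\psi\psi')=0$$
for all Cauchy data. Hence $\beta=0$ and $\operatorname{Im}q=0$. ∎

Write $H_\pm=G\pm fJ$. Both determinants equal $D$, so
$$G_{12}=G_{21},\qquad \det G=D+f^2 . \tag{9}$$
At $E=0$, the matrix $G$ represents $S_0$ at $x_0$. Thus $G_{22}=\rho$, $G_{21}=-\rho_z$ and $G_{12}=-\rho_{\bar z}$. By (9), $\rho_y=0$ on the core, so $T_2$ is constant there.

The core therefore lies in a plane that the surface meets orthogonally. By Schwarz reflection, $X(\bar z)$ is the mirror image of $X(z)$. The reflection sends $O_+=0$ to $O_-=0$, so its plane contains the origin.

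## 4. At most two gaps

The operator $-\partial_x^2+q$ is now self-adjoint. Its spectrum begins at $e_0$ and contains $[E_-,E_+]$. At an edge of the spectrum, $M$ is a nontrivial real Jordan block, so every invariant real symmetric form is degenerate. By (9), every edge solves $D+f^2=0$.

By (8), $D+f^2>0$ on $[E_-,E_+]$. So the edges are solutions of $\Phi=1$, where $\Phi=-f^2/D$, lying in $(\lambda_1,E_-)\cup(E_+,\infty)$.

On $(E_+,\infty)$, put $w=1/E$. Then $1/\Phi$ is a positive constant times
$$w^2\Big(\frac1{E_+}-w\Big)\Big(w+\frac1{|E_-|}\Big)\prod_i\Big(\frac w{w+1/|\lambda_i|}\Big)^2 .$$
This function is strictly log-concave, so there are at most two edges in this interval.

On $(\lambda_1,E_-)$, put $\Pi=(E-E_-)(E-E_+)$. We have
$$\frac{\Phi'}\Phi=\frac4E+\sum_i\frac2{E-\lambda_i}-\frac1{E-E_-}-\frac1{E-E_+},\qquad \Big(\frac{\Pi}{E-u}\Big)''=\frac{2\Pi(u)}{(E-u)^3}.$$
The last expression is positive for $u=0$ and $u=\lambda_i$, and zero for $u=E_\pm$. So $\Pi\Phi'/\Phi$ is strictly convex, and $\Phi$ has at most two critical points. Hence there are at most three edges in this interval, one of which is $e_0$.

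This proves Theorem A except for the statement about $g=0$, which follows from (11) below.

## 5. Proof of Theorem B

### 5.1 Classical facts

We use the following facts about real finite-gap potentials with spectrum $\mathcal E$. This class includes all smooth real periodic potentials with that spectrum. See [IM], [BBEIM, Ch. 3] and [GH, Ch. 1].

**(F1)** There is a polynomial $F(z,E)=\prod_{j=1}^g(E-\gamma_j(z))$, whose coefficients are differential polynomials in $q$, such that
$$\Xi=\begin{pmatrix}\frac12F''-(q-E)F&-\frac12F'\\-\frac12F'&F\end{pmatrix}$$
has determinant $R$ and defines a bilinear form on solutions that is independent of $z$. Also $q=\sum e_i-2\sum\gamma_j$. For real $x$, the point $\gamma_j(x)$ oscillates across the closed $j$-th gap. In particular, $F$ and $\sqrt R$ have the same sign in the interior of $\mathcal E$.

**(F2)** The potential is $L$-periodic if and only if all $Lp_j\in\pi\mathbb Z$. The function $p$ is strictly increasing on each band. In the interior of $\mathcal E$, it equals the mean value of $|\sqrt R/F|$ over $x\in\mathbb R$.

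**(F3)** Let $\Gamma$ be the compact Riemann surface of $\sqrt R$. Take the cycles $\mathfrak a_j$ over the bounded gaps as $a$-cycles, and choose $b$-cycles so that the period matrix is imaginary. Let $\mathcal A$ be the normalized Abel map based at $\infty$, let $\Theta$ be the Riemann theta function, and let $2\pi U\in\mathbb R^g$ be the vector of $b$-periods of $dp$. The potentials are parametrized bijectively by
$$q_\xi(z)=\text{const}-2\partial_z^2\log\Theta(Uz+\xi),\qquad \xi\in\mathbb R^g/\mathbb Z^g.$$
For real $\xi$, the function $P\mapsto\Theta(\mathcal A(P)+\xi)$ vanishes only on the cycles $\mathfrak a_j$.

For a capillary annulus, $G$ and $\Xi$ are both symmetric and $M$-invariant. They are therefore proportional wherever $\Delta^2\ne4$. The factor $\chi(E)$ is independent of $x_0$. It is entire, because $F(\cdot,E)\not\equiv0$ for each $E$. Thus
$$G=\chi\,\Xi,\qquad R\chi^2=D+f^2 . \tag{10}$$
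At $E=0$ this gives, on the core,
$$\rho(x)=\frac{|F(x,0)|}{|R(0)|^{1/2}},\qquad \pi n=\int_0^L\frac{dx}\rho=Lp(0). \tag{11}$$
The core has speed $\rho$ and curvature $2/\rho^2$. By uniqueness in Björling's problem, $q$ determines $X$ up to a Euclidean isometry. If $g=0$, the core is a circle and $X$ is a catenoid. From now on $g\ge1$.

### 5.2 A Cauchy integral

For any $\mathcal E$ containing $[E_-,E_+]$ in its interior, define on the upper half-plane
$$\ell(E)=\sqrt{R(E)}\int_{\mathcal E}\frac{\varsigma(u)\,du}{\sqrt{R(u)}\,(E-u)} . \tag{12}$$

**Lemma 4.**

(a) *The function $\ell$ extends continuously to $\mathbb R\setminus\{E_\pm\}$, and $\ell=\log|E-E_\pm|+O(1)$ near $E_\pm$. It is imaginary on $\mathbb R\setminus\mathcal E$, and $\operatorname{Im}\ell=-\pi\varsigma$ on $\mathcal E$.*

(b) *Condition (2) holds if and only if $\ell=O(E^2)$ at $0$ and $\ell=O(k)$ at $\infty$. In that case $m_{g-1}>0$, and $\ell+\pi i=m_{g-1}k+O(1/k)$ is meromorphic in $k$ at $\infty$.*

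*Proof.* Cauchy's theorem gives
$$\sqrt{R(E)}\int_{\mathcal E}\frac{du}{\sqrt{R(u)}(E-u)}=-\pi i,\qquad \int_{\mathcal E}\frac{u^i\,du}{\sqrt{R(u)}}=0\quad(0\le i<g). \tag{13}$$
So replacing $\varsigma$ by $\varsigma-c$ in (12) replaces $\ell$ by $\ell+\pi ic$. Taking $c=\varsigma(e_i)$ gives continuity at $e_i$. The rest of (a) is the Plemelj formula.

Taking $c=1$ gives a compactly supported density, and hence a convergent expansion at $\infty$:
$$\ell+\pi i=\sqrt R\,\Big(\sum_{i=0}^{g-1}m_iE^{-i-1}+O(E^{-g-1})\Big).$$
At $0$ we have $\ell=-\sqrt R\,(m_{-1}+m_{-2}E+O(E^2))$. This proves the equivalence in (b).

Finally, $\varsigma/\sqrt R$ alternates in sign on the $g+2$ components of $\mathcal E\setminus[E_-,E_+]$, and it is positive on the last. Choose a monic polynomial $P$ of degree $g+1$ with the same signs. By (2), $m_{g-1}=\int_{\mathcal E}\varsigma\,u^{-2}P\,du/\sqrt R>0$. ∎

### 5.3 Necessity

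The conditions on $L$ follow from (F2) and (11).

Put $\Lambda=f-\chi\sqrt R$. By (10), $\Lambda\,(f+\chi\sqrt R)=-D$. So $\Lambda^2/D$ has a holomorphic logarithm $\tilde\ell$ on the upper half-plane with $\tilde\ell(0)=0$. It satisfies
$$\sinh^2(\tilde\ell/2)=f^2/D, \tag{14}$$
so $\tilde\ell=O(E^2)$ at $0$. We check that $\tilde\ell$ has the boundary behaviour in Lemma 4(a).

- On $\mathcal E$ the function $e^{\tilde\ell}$ is real, and on $(E_-,E_+)$ it is positive.
- On $[E_-,E_+]$ we have $\chi\sqrt R>0$. Indeed, it has no zero there by (10), and $\chi F=\rho>0$ at $E=0$. Since $f(E_\pm)>0$, the function $e^{\tilde\ell}$ has simple zeros at $E_\pm$. Hence $\operatorname{Im}\tilde\ell=-\pi\varsigma$ on the band containing $0$.
- On $\mathbb R\setminus\mathcal E$ we have $|e^{\tilde\ell}|=1$. On a bounded gap, $e^{\tilde\ell}$ equals $-1$ at both ends. It never equals $1$ there, by (8) and (14). So $\tilde\ell$ has the same value at both ends, and $\operatorname{Im}\tilde\ell=-\pi\varsigma$ on all of $\mathcal E$.

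Near $k=\infty$, the function $\Lambda$ is holomorphic in $k$ and has no zeros. It has exponential type, by (7) and the equation $\Lambda^2-2f\Lambda-D=0$. So it is a power of $k$ times the exponential of a function with at most a simple pole at $\infty$. Hence $\tilde\ell=O(k)$.

The function $(\tilde\ell-\ell)/\sqrt R$ has real boundary values away from finitely many points. At those points it grows at most like the inverse square root of the distance. By reflection it is entire, and it tends to $0$ at $\infty$. So $\tilde\ell=\ell$, and Lemma 4(b) gives (2). Comparing (14) with (7) as $k\to+\infty$ gives $m_{g-1}=4t$.

### 5.4 Sufficiency

Assume the conditions of Theorem B. Take the branch of $\sqrt D$ on the upper half-plane with $\sqrt{D(0)}=1$, and define
$$f=-\sqrt D\,\sinh(\ell/2),\qquad \chi=\sqrt D\,\cosh(\ell/2)/\sqrt R .$$
By Lemma 4(a) and reflection, these extend to real entire functions. They satisfy $R\chi^2=D+f^2$, and $f=O(E^2)$ at $0$.

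The function $\Lambda=f-\chi\sqrt R=-\sqrt D\,e^{\ell/2}$ is holomorphic on $\Gamma\setminus\{\infty\}$. Its only zeros are simple zeros $P_\pm$ over $E_\pm$. By Lemma 4(b),
$$\Lambda=sEe^{2tk}(1+O(1/k)). \tag{15}$$

**Step 1: $q$ has no pole in $|y|\le t$.** Let $\mathcal C$ be the component containing $0$ of the open set
$$\{\eta\in\mathbb R^g:\ \Theta\ne0\text{ on }\mathbb R^g+i\eta\}.$$
Bochner's tube theorem says that a holomorphic function on a connected tube extends to its convex hull [Hö, §2.5]. Applied to $1/\Theta$, it shows that $\mathcal C$ is convex. Also $\mathcal C=-\mathcal C$, since $\Theta$ is even.

On the connected set $\Gamma\setminus\bigcup\mathfrak a_j$, the map $\operatorname{Im}\mathcal A$ is single-valued. By (F3), it takes values in $\mathcal C$.

By Lemma 4(a), $\ell$ has equal values at the two ends of each bounded gap. So $\Lambda$ has winding number zero along each $\mathfrak a_j$. Hence $d\log\Lambda-2t\,dp$ is the normalized differential of the third kind with residues $1,1,-2$ at $P_+,P_-,\infty$. By Riemann's bilinear relation, its $b$-periods are $2\pi i(\mathcal A(P_+)+\mathcal A(P_-))$. Taking real parts gives
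$$tU=\tfrac12\operatorname{Im}\mathcal A(P_+)+\tfrac12\operatorname{Im}\mathcal A(P_-)\in\mathcal C .$$
Thus $yU\in\mathcal C$ for $|y|\le t$, as required.

**Step 2: the surface.** Put $G=\chi\Xi$. At $E=0$ this form is positive definite with determinant one. Choose $G$-orthonormal solutions $\varphi_1,\varphi_2$ at $E=0$ that are real on the real axis. Their Wronskian is $\pm1$. So
$$\rho=|\varphi_1|^2+|\varphi_2|^2$$
is positive, solves (3), is even in $y$, and satisfies $\rho_{zz}=q\rho$. Let $X$ be the corresponding immersion of the strip. At $E=0$ we have $S_0=|W(\varphi_1,\psi)|^2+|W(\varphi_2,\psi)|^2$, which is the Hermitian form with matrix $G$.

**Step 3: the boundary condition.** Regard $H=G+fJ$ as a bilinear form $H(\varphi,\psi)$ on solutions, with $J=-iW$. Let $h(x,E)$ be its matrix in terms of the Cauchy data of $\varphi$ at $x-it$ and of $\psi$ at $x+it$. It is entire in $E$ and has determinant $D$.

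By (F1), for large $k$ there are solutions $\psi_\pm$ with
$$\psi_\pm'/\psi_\pm=(\tfrac12F'\pm i\sqrt R)/F=\pm ik+O(1/k).$$
They satisfy $\Xi(\cdot,\psi_\pm)=\pm\sqrt R\,J(\cdot,\psi_\pm)$. By (15),
$$H(\cdot,\psi_\pm)=sEe^{\mp2tk}(1+O(1/k))\,J(\cdot,\psi_\pm).$$
Evaluate the Wronskian at $x-it$. Each component of the Cauchy data of $\psi_\pm$ there is $e^{\pm2tk}(1+O(1/k))$ times its value at $x+it$, so the exponentials cancel. The vectors $(\psi_\pm,\psi'_\pm/k)$ are proportional to $(1,\pm i)+O(1/k)$. It follows that $\widehat h=sE(J+O(1/k))$. By Liouville's theorem,
$$h(x,E)=h(x,0)+E\big(sJ+\operatorname{diag}(\beta(x),0)\big).$$

For real $E$, take $\varphi(z)=\overline{\psi(\bar z)}$. By Step 2, $H(\varphi,\psi)$ equals $S_0+E(\tilde\beta(x)|a|^2+sS_2)$ at $x+it$, for some function $\tilde\beta$. The determinant forces $\tilde\beta=2\delta$. Thus $h_+$ is constant along $y=t$, with $H_+=G+fJ$, and (6) gives (4) there.

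By symmetry, (4) also holds on $y=-t$, with $H_-=G-fJ$. Since $f=O(E^2)$, Lemma 1 gives $O_+=O_-$. Translate this point to the origin.

**Step 4: closing.** On the core, $\rho=|F(x,0)|/|R(0)|^{1/2}$. By (F2), it is $L$-periodic, and the tangent turns through $2Lp(0)\in2\pi\mathbb Z$ in one period. By Björling uniqueness, $X(z+L)-X(z)$ is constant. The constant vanishes because the boundary lies on a sphere. ∎

## 6. Proof of Theorem C

### 6.1 One gap above $E_+$

For $g=1$ and $e_0<E_-<E_+<e_1$, put
$$v_1=|e_0|/e_1,\qquad v_2=|e_0|/e_2,\qquad V_\pm=|e_0/E_\pm|.$$
Then $0<v_2<v_1<V_+$ and $V_->1$, while
$$|e_0|=\tfrac12(V_++V_-),\qquad \tan^2(\theta/2)=V_+/V_- .$$
Let $\phi(v)=|v/(1+v)|^{1/2}$, and define
$$I(v_1,v_2)=\frac2\pi\int_0^{\pi/2}\phi(v_1\cos^2\tau+v_2\sin^2\tau)\,d\tau .$$
On $[0,\infty)^2$, this function is symmetric, concave, strictly increasing in each variable, and less than $1$. Also $I(V,0)=\frac2\pi\arctan\sqrt V$.

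By (F1), $\gamma=\gamma_1$ solves $\gamma'^2=-4R(\gamma)$. By (F2), its least period is $\pi/p_1$. The substitution $v=|e_0|/\gamma$ gives
$$\frac{p(0)}{p_1}=\frac1\pi\int_{e_1}^{e_2}\frac{|R(0)|^{1/2}\,d\gamma}{\gamma\,|R(\gamma)|^{1/2}}=I(v_1,v_2). \tag{16}$$

**Lemma 5.** *For each $v_1>v_2>0$, condition (2) has exactly one solution $(V_-,V_+)$, and it depends continuously on $(v_1,v_2)$. As $v_2\to0$, we have $(V_-,V_+)\to(1,v_1)$, locally uniformly in $v_1$. Moreover,*
$$I(v_1,v_2)>\tfrac2\pi\arctan\sqrt{V_+}>\theta/\pi . \tag{17}$$

*Proof.* Let $d\sigma=\phi(v)\,|(v-v_1)(v-v_2)|^{-1/2}dv$, and put
$$A_1=[-V_-,-1],\qquad A_2=[v_1,V_+],\qquad A_3=[0,v_2].$$
Under $v=|e_0|/u$, the conditions $m_{-1}=m_{-2}=0$ become
$$\sigma(A_1)+\sigma(A_2)=\sigma(A_3),\qquad \int_{A_1\cup A_2}v\,d\sigma=\int_{A_3}v\,d\sigma .$$
The measure $\sigma$ has infinite mass at both ends of $\mathbb R$. So the solutions of the first equation are parametrized by $\sigma(A_2)\in[0,\sigma(A_3)]$. Along this interval, the mean of $v$ on $A_1\cup A_2$ increases strictly from a negative value to a value above $v_1$. The mean on $A_3$ lies in $(0,v_2)$. This gives existence, uniqueness and continuity. The limit statement holds because $\sigma(A_3)\to0$.

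The reflection $v\mapsto v_1+v_2-v$ and the monotonicity of $\phi$ give $\sigma(A_3)<\sigma([v_1,v_1+v_2])$. Hence $V_+<v_1+v_2$. By monotonicity, concavity and symmetry,
$$I(v_1,v_2)>I(v_1,V_+-v_1)\ge I(V_+,0).$$
Finally, $V_+>V_+/V_-=\tan^2(\theta/2)$. ∎

### 6.2 Annuli with $n=1$

An embedded annulus has a simple core, so $n=1$.

Suppose that $n=1$ and $g\ge1$. By (11), $Lp(0)=\pi$. A bounded gap below $0$ would give $0<Lp_1<\pi$, contrary to (F2). So we are in the situation of §6.1, with
$$I(v_1,v_2)=1/r,\qquad r=Lp_1/\pi\in\mathbb Z .$$
Since $I<1$, we have $r\ge2$. By (17),
$$\theta<\pi/r\le\pi/2,\qquad |e_0|<E_+ . \tag{18}$$
After a translation in $x$, the function $\gamma$ is even with period $L/r$. By (11), this gives the dihedral symmetry.

Conversely, by Theorem B and Lemma 5, each point of $\{I=1/r,\ v_1>v_2>0\}$ gives an annulus with $n=1$. It is unique up to congruence, since one-gap potentials with the same spectrum are translates of each other. This level set is an arc parametrized by $v_2\in(0,1/(r^2-1))$. As $v_2\to0$, we have $v_1\to\tan^2(\pi/2r)$, so $\theta\to\pi/r$.

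Parts 1–3 will follow once we show that these annuli are embedded.

### 6.3 Embeddedness

Let $d\mu=|R|^{-1/2}du$ and $2\omega=\mu([e_2,\infty))$. The condition $m_{-2}=0$ implies
$$\int_{e_0}^{E_-}u^{-2}d\mu<\int_{E_+}^{e_1}u^{-2}d\mu.$$
Since $|e_0|<E_+$, we get $\mu([e_0,E_-])<\mu([E_+,e_1])$. Therefore
$$4t=m_0=\mu([e_0,E_-])-\mu([E_+,e_1])+2\omega<2\omega .$$

Normalize $\gamma(0)=e_2$, so that $\gamma=\text{const}-\wp(z+i\omega)$. The half-period formula for $\wp$ reads
$$(\gamma(z)-e_2)(\gamma(z+i\omega)-e_2)=(e_2-e_1)(e_2-e_0).$$
The right side is less than $e_2^2$, because $|e_0|<e_1$. On $y=-\omega/2$ the left side is $|\gamma-e_2|^2$. By symmetry and the maximum principle, $|\gamma-e_2|<e_2$ on $|y|\le\omega/2$. Hence $\operatorname{Re}\gamma>0$ on $|y|\le t$.

Take the constant vector $T_2|_{y=0}$ as the vertical direction. The harmonic functions $\partial_yX_3$ and $|R(0)|^{-1/2}\operatorname{Re}\gamma$ are even in $y$ and agree on the core, so they are equal. Thus $(T_2)_3>0$ everywhere. By (1), $X_3>0$ and $N_3<0$ for $0<y\le t$.

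It follows that horizontal projection is a local diffeomorphism on $0<y<t$. Also $T_1$ is never vertical, so each curve $y=\text{const}$ projects to a regular curve of turning number one.

On $y=t$ we have $X\times T_1=\pm(\delta T_2-sN)$. Its vertical component is nonzero, since $\delta>0$ by (18). So the polar angle of the projected boundary curve is strictly monotone, and its winding number about $0$ equals its turning number. It is therefore a Jordan curve, oriented like the convex core.

A point off these two curves has at most one preimage in $0<y<t$, because the number of preimages is the absolute difference of two winding numbers in $\{0,1\}$. The projection is open, so it is injective on $0<y<t$. Only the core meets the mirror plane, and only the boundary meets the sphere. Hence $X$ is an embedding.

### 6.4 One embedded boundary curve

Let $\theta=\pi/2$, and suppose that the curve $y=t$ is embedded. Its geodesic curvature in the sphere is $\pm2/\rho^2\neq0$. A simple closed spherical curve with this property is strictly convex, so it meets every open hemisphere in a connected set.

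Fix a horizontal unit vector $e$, and let $u=\langle X_y,e\rangle$ on $0\le y\le t$. This harmonic function vanishes on the core and equals $\rho\langle X,e\rangle$ on $y=t$. By the maximum principle, every component of $\{u>0\}$ or $\{u<0\}$ reaches $y=t$. So each of these two sets is connected.

If $n\ge2$, then $\langle X_x,e\rangle$ changes sign at least four times on the core. So $u_y=-\langle X_{xx},e\rangle$ has alternating signs at four cyclically ordered points of the core. Join the two positive points through $\{u>0\}$ and the two negative points through $\{u<0\}$. These arcs are disjoint, which contradicts the Jordan curve theorem.

Thus $n=1$, and (18) forces $g=0$. The surface is a singly covered free boundary piece of a catenoid, that is, the critical catenoid. ∎

## 7. Proof of Theorem D

Condition (2) and the ratios $p(0):p_1:p_2$ are invariant under simultaneous scaling of $\mathcal E$ and $E_\pm$. It therefore suffices to find a two-gap solution of (2) with $E_++E_-=0$ for which
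$$Q_0=p(0)/p_2\qquad\text{and}\qquad Q_1=p_1/p_2$$
are rational. For $u_0\le-2$ and small $\varepsilon>0$, consider
$$\mathcal E=[u_0-\varepsilon,u_0+\varepsilon]\cup[-1,1/v_1]\cup[1/v_2,\infty).$$
Put $R_1=(u+1)(u-1/v_1)(u-1/v_2)$.

**The moment conditions.** Condition (2) is equivalent to
$$m_{-1}-u_0m_{-2}=0,\qquad m_0-u_0m_{-1}=0,\qquad m_0=0 .$$
Substituting $u=u_0+\varepsilon\cos\tau$ on the narrow band shows that the moments are smooth up to $\varepsilon=0$.

At $\varepsilon=0$, the first two equations are those of Lemma 5. Their Jacobian in $(E_-,E_+)$ is a nonzero multiple of $E_-^{-2}E_+^{-1}-E_+^{-2}E_-^{-1}\ne0$. So on any compact box of parameters $(v_1,v_2,u_0)$, they determine $E_\pm$ continuously for small $\varepsilon\ge0$.

By (13), at $\varepsilon=0$ the remaining moment is
$$m_0=\int_{-1}^{E_+}\frac{(1-\varsigma)\,du}{(u-u_0)|R_1(u)|^{1/2}}-\frac{2\pi}{|R_1(u_0)|^{1/2}} .$$
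It is positive for very negative $u_0$, locally uniformly in $(v_1,v_2)$. For $u_0=-2$ and $v_2\to0$, Lemma 5 gives
$$m_0/\sqrt{v_2}\to-\pi/\sqrt{2+1/v_1}<0.$$

**The ratios.** As $\varepsilon\to0$, the zero $\zeta_1$ of $dp$ tends to $u_0$. Otherwise, the integral over the first gap would diverge logarithmically along a subsequence. So $dp$ tends to the one-gap differential, and its integral over the narrow band tends to zero. Thus $Q_0$ and $Q_1$ extend continuously to $\varepsilon=0$, with values $I(v_1,v_2)$ and $0$. For $\varepsilon>0$ we have $Q_1>0$.

**Choice of a box.** Put $Z=E_++E_-$, and let $v_1\in[\frac12,2]$. We make the first three choices at $\varepsilon=0$.

1. Choose $\eta>0$ so small that, for $v_2\le\eta$, we have $Z>0$ at $v_1=\frac12$, $Z<0$ at $v_1=2$, and $m_0<0$ at $u_0=-2$.

2. By (17), $Q_0>\frac12$ on the compact set $\{Z=0,\ v_2=\eta\}$. Choose a rational $r_0>\frac12$ below its minimum there. On $\{Z=0\}$, Lemma 5 gives $Q_0\to I(1,0)=\frac12$ as $v_2\to0$. So we can choose $\eta'\in(0,\eta)$ with $Q_0<r_0$ on $\{Z=0,\ v_2=\eta'\}$. For large $K$, the function
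$$\widetilde Q=Q_0-r_0+K|Z|(2v_2-\eta-\eta')$$
is positive on $v_2=\eta$ and negative on $v_2=\eta'$.

3. Choose $u_*<-2$ such that $m_0>0$ at $u_0=u_*$ for all $v_1\in[\frac12,2]$ and $v_2\in[\eta',\eta]$.

4. Choose $\varepsilon_0>0$ so that these strict signs persist for $\varepsilon\le\varepsilon_0$. Then choose a rational $r_1>0$ below the minimum of $Q_1$ on the face $\varepsilon=\varepsilon_0$.

On the box $[\frac12,2]\times[\eta',\eta]\times[u_*,-2]\times[0,\varepsilon_0]$, each of the four functions
$$Z,\qquad \widetilde Q,\qquad m_0,\qquad Q_1-r_1$$
has opposite signs on the corresponding pair of faces. By the Poincaré–Miranda theorem, they have a common zero. At that point $\varepsilon>0$, $Q_0=r_0$ and $Q_1=r_1$. Theorem B now gives a free boundary annulus with $g=2$.

Given any free boundary annulus with $g=2$, Theorem B applies to every potential $q_\xi$ with the same spectrum, and the construction depends continuously on $\xi$. An annulus determines its coordinate $z$ up to real translation, sign and conjugation. So $\xi$ and $\xi'$ give congruent immersions, allowing reparametrization, only if $\xi'\in\pm\xi+\mathbb RU$. Since $q_\xi$ is periodic, this set is a union of at most two closed curves in $\mathbb R^2/\mathbb Z^2$. A short one-sided transversal starting at $\xi$ gives the required family. ∎
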